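\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qn}[thm]{Question}

\newcommand{\sym}{\mathrm{Sym}}
\newcommand{\alt}{\mathrm{Alt}}
\newcommand{\sh}{\mathrm{Sh}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}

\title{Generalised shuffles mix in logarithmic time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A many handed dealer cuts $N=kn$ cards into $k$ piles and gathers them one row at a time. Using the same order for every row gives the perfect shuffles, which generate the generalised shuffle groups of Amarra, Morgan and Praeger. We study the dealer who chooses the order for each row at random from a transitive group $P\leqslant\sym(k)$. We prove that the whole deck is mixed after $\Theta(\log N)$ shuffles, for every such $P$ and with no arithmetic condition on $n$. For $k=2$ this is the Thorp shuffle, and $27\log_2N$ shuffles suffice for every large even $N$. The previous bound was $O(\log^4N)$, and the optimal order was known only for powers of $2$. For $P=\sym(k)$ we obtain the order $\log N/\log k$ uniformly in $k$. The same method shows that the interchange process on any weighted graph with spectral gap $\lambda$ mixes in time $O(\lambda^{-1}\log N)$, which is the case of a full deck in a conjecture of Oliveira.
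\end{abstract}

\maketitle

\section{Introduction}

Two things can be asked about a method of shuffling cards: which orderings can it produce, and how long does it take to produce a random one? For the perfect shuffles of a many handed dealer the first question has been studied closely. This paper is about the second, for a dealer who is no longer perfect.

Write $[u]=\{0,\dots,u-1\}$. A deck of $N=kn$ cards, with $k,n\geqslant2$, is cut into $k$ piles of $n$ cards, so that position $an+b$ is at depth $b$ in pile $a$. The $k$ positions at depth $b$ form \emph{row} $b$. Gathering the rows in turn, each from left to right, gives the standard shuffle
\[
\sigma: an+b\mapsto bk+a\qquad(a\in[k],\ b\in[n]).
\]
If the piles may first be rearranged by any element of a group $P\leqslant\sym(k)$, then the resulting shuffles generate the \emph{generalised shuffle group} $\sh(P,n)$ of Amarra, Morgan and Praeger \cite{AMP}. Diaconis, Graham and Kantor \cite{DGK} determined $\sh(\sym(2),n)$. The description of $\sh(\sym(k),n)$ conjectured by Medvedoff and Morrison \cite{MM} was proved for three families in \cite{AMP}, and in general by Xia, Zhang, Zhang and Zhu \cite{XZZZ}. Marsh \cite{Marsh} has recently treated the groups $P$ that contain the standard $k$-cycle. The answers depend on the arithmetic of $n$. For instance, in the \emph{power case} $n=k^f$ the group is only $P\wr C_{f+1}$ \cite[Theorem 1.4]{AMP}. Even when the group is large, a count shows that about $N\log N/\log|P|$ perfect shuffles are needed to reach most of its elements.

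Suppose instead that each row may be gathered in its own order. For $\bm\tau=(\tau_0,\dots,\tau_{n-1})\in P^n$ we define the \emph{row shuffle}
\[
\sigma_{\bm\tau}: an+b\mapsto bk+a^{\tau_b}.
\]
The perfect shuffles are those with all $\tau_b$ equal. Let $\mu_t$ be the law of a product of $t$ independent, uniformly chosen row shuffles. Let $U_t$ be the uniform distribution on $\sym(N)$ if $P$ contains an odd permutation, and on the coset $\sigma^t\alt(N)$ otherwise. We put
\[
d(t)=\|\mu_t-U_t\|_{\TV}\qquad\text{and}\qquad \tmix(P,n)=\min\{t\mid d(t)\leqslant1/4\}.
\]
We consider only transitive groups $P$. If $P$ is intransitive and $n=k^f$, then the top card cannot even reach every position.

For $P=\sym(2)$ this model was introduced by Thorp \cite{Thorp} in 1973. Counting gives a lower bound of order $\log N$, and a matching upper bound has long been expected. The first polylogarithmic bound is due to Morris \cite{Morris08}, for $N$ a power of $2$. He later found an argument for all decks.

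\begin{thm}[\cite{Morris09}]\label{thm:morris}
For every $n$, the Thorp shuffle on $N=2n$ cards has mixing time $O(\log^4N)$.
\end{thm}

As far as we know, this is still the best bound for general $n$. For $N=2^m$ it was improved to $O(m^3)$ by Morris \cite{Morris13}, and in 2026 two preprints went further. Jiang \cite{Jiang} obtained a subquadratic bound, and a preprint of OpenAI obtained the optimal order.

\begin{thm}[\cite{OpenAI}]\label{thm:openai}
For the Thorp shuffle on $2^m$ cards, $d(1600m)\to0$ as $m\to\infty$.
\end{thm}

In the power case the positions form a cube, and successive shuffles act on successive coordinates. For other values of $n$ there is no such product structure. We show that none is needed.

\subsection{Main results}

Our bound involves one parameter of the pile group. For $\Phi\subseteq[k]$, let $K_\Phi$ be the subgroup of $P$ that fixes every pile outside $\Phi$. For $0<\delta<1$, let $\Phi$ contain $0$, and contain each other pile independently with probability $\delta$. Set
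\[
\beta(P,\delta)=\E\,\frac1{|0^{K_\Phi}|}\qquad\text{and}\qquad \beta(P)=\beta(P,1/5).
\]
The choices $\Phi=\{0\}$ and $\Phi=[k]$ show that $1/k<\beta(P,\delta)<1$ whenever $P$ is transitive.

\begin{thm}\label{thm:main}
Let $k\geqslant2$ and let $P\leqslant\sym(k)$ be transitive. Then, as $n\to\infty$, with $N=kn$,
\[
\frac{k(\log N-2)}{\log|P|}\ \leqslant\ \tmix(P,n)\ \leqslant\ (4+o(1))\,\frac{\log N}{\log(1/\beta(P))}.
\]
\end{thm}

Thus the exceptional behaviour of the groups $\sh(P,n)$ disappears: the theorem holds for powers of $k$ and for all other $n$, and for regular and imprimitive $P$. Since $\beta(\sym(2))=9/10$ and $4/\log_2(10/9)<27$, we obtain the order of the mixing time in Thorp's problem for all decks.

\begin{cor}\label{cor:thorp}
For all sufficiently large even $N$, the mixing time of the Thorp shuffle on $N$ cards lies between $2\log_2N-6$ and $27\log_2N$.
\end{cor}

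When every order of the piles is allowed, we can let the number of hands grow with the deck in any way.

\begin{thm}\label{thm:sym}
There is an absolute constant $C$ such that, for all $k,n\geqslant2$ with $N=kn$ sufficiently large,
\[
\frac{\log N-2}{\log k}\ \leqslant\ \tmix(\sym(k),n)\ \leqslant\ C\,\frac{\log N}{\log k}.
\]
\end{thm}

The case $k=n$ is H\aa stad's theorem \cite{Hastad} that the square lattice shuffle mixes in a bounded number of rounds. Mixing also answers the first of our two questions.

\begin{cor}\label{cor:reach}
If $t\geqslant2\tmix(P,n)$, then every permutation in the support of $U_t$ is a product of exactly $t$ row shuffles. In particular, for $P$ fixed and transitive and $n$ large, $O(\log N)$ row shuffles produce every ordering that parity permits.
\end{cor}

For $P=\sym(k)$ this says that the shuffle-exchange network on $kn$ inputs is rearrangeable in logarithmic depth. For $N=k^m$ the better bound $3m-3$ is known; see \cite{Chojecki} for that problem and its history.

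\subsection{From one card to the deck}

All of these results come from a statement about a single card. Let $\mu$ be any probability distribution on $\sym(N)$, and let $g$ have law $\mu$. Independently of $g$, choose a set $S$ of $\varphi$ cards uniformly at random, and then a uniformly random card $x\in S$. An observer is told $S$, $x$ and the final position $z^g$ of every card $z\notin S$. Let $q$ be the observer's conditional law for $x^g$, which is supported on $S^g$. We define
\[
\Delta_\varphi(\mu)=\E\sum_{y\in S^g}\Big(q(y)-\frac1\varphi\Big)^2\qquad\text{and}\qquad \Delta(\mu)=\max_{N/5<\varphi\leqslant N}\Delta_\varphi(\mu).
\]
To allow for parity, put $s=\E\,\sgn(g)$, and let $V_\mu$ be the distribution which gives mass $(1+s^2\sgn(h))/N!$ to $h\in\sym(N)$.

\begin{thm}\label{thm:reduction}
There is an absolute constant $C_0$ such that, for $N\geqslant10$ and every distribution $\mu$ on $\sym(N)$,
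\[
\|\mu*\mu-V_\mu\|_{\TV}\leqslant11N\sqrt{\Delta(\mu)}+C_0N^{-1/20}.
\]
\end{thm}

The plan of first randomising most of the cards, and then restricting representations to a product of smaller symmetric groups, is one that we recall from the work on $2^m$ cards in \cite{OpenAI}. We claim no novelty for that step (Lemma~\ref{lem:fourier}), but prove it in full. Following one card conditionally on the paths of other cards is also an established technique; see \cite{Morris08,MRS}. Our contribution is the estimation of $\Delta$ without a product structure. It rests on the fact that $S$ is random, so that the positions occupied by $S$ form a uniformly random set at all times.

The same fact deals with a dealer who exchanges two cards at a time. Let $c_{ab}=c_{ba}\geqslant0$ be the edge weights of a connected graph on $[N]$. In the \emph{interchange process}, the cards in positions $a$ and $b$ are exchanged at rate $c_{ab}$. The \emph{spectral gap} $\lambda$ of a single card is the minimum of $\sum_{a<b}c_{ab}(h(a)-h(b))^2$ over real functions $h$ with $\sum h(a)=0$ and $\sum h(a)^2=1$.

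\begin{thm}\label{thm:interchange}
There is an absolute constant $C$ such that the interchange process on every connected weighted graph with $N\geqslant2$ vertices has total variation mixing time at most $C\lambda^{-1}\log N$.
\end{thm}

Oliveira \cite{Oliveira} conjectured that the interchange and exclusion processes mix, up to a universal constant, at least as fast as the same number of independent random walks. For $N$ independent walks the mixing time has order $\lambda^{-1}\log N$ (see \cite{HP}), so Theorem~\ref{thm:interchange} is the case of $N$ particles. The same bound follows for every exclusion process on the graph, since these are projections of the interchange process. Hermon and Pymar \cite{HP} obtained bounds of this kind for the exclusion process under additional hypotheses on the graph. We do not know of an earlier proof for all graphs.

\subsection{Summary and questions}

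Theorem~\ref{thm:reduction} is proved in Section~\ref{sec:reduction}. We estimate $\Delta$ for row shuffles in Section~\ref{sec:onecard}, and deduce Theorems~\ref{thm:main} and~\ref{thm:sym} and their corollaries in Section~\ref{sec:proofs}. Theorem~\ref{thm:interchange} is proved in Section~\ref{sec:interchange}.

We have not determined the leading constant in Theorem~\ref{thm:main}. For regular $P$ our upper constant is exponential in $k$, while the lower one is $k/\log k$.

\begin{qn}
Does $\tmix(P,n)/\log N$ converge for every transitive $P$, as $n$ runs through all integers? Is the limit bounded by an absolute multiple of $k/\log|P|$?
\end{qn}

Our method also says nothing about the perfect dealer, for whom the paths of a few cards reveal every shuffle that was used.

\begin{qn}
Fix $P$. If $\sh(P,n)\geqslant\alt(N)$, do $O(N\log N)$ random perfect shuffles mix the deck, up to parity?
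\end{qn}

\section{Preliminaries}

Permutations act on the right, and card $x$ starts in position $x$. For a function $h$ on a finite set, $\|h\|$ and $\|h\|_1$ are its $\ell^2$- and $\ell^1$-norms with respect to counting measure. Total variation distance is half the $\ell^1$-distance. For a matrix, $\|\cdot\|$ is the Hilbert--Schmidt norm. We write $\one_Y$ for the indicator function of a set $Y$, and $\one_y$ when $Y=\{y\}$. Logarithms are natural unless a base is shown.

\begin{lem}\label{lem:lower}
The function $d(t)$ is non-increasing, and $\tmix(P,n)\geqslant k(\log N-2)/\log|P|$.
\end{lem}

\begin{proof}
The first assertion holds since $U_t*\mu_1=U_{t+1}$ and convolution does not increase total variation distance. The support of $\mu_t$ has at most $|P|^{nt}$ elements, each of $U_t$-mass at most $2/N!$. So $d(t)\leqslant1/4$ implies that $|P|^{nt}\geqslant3N!/8$, and hence that $nt\log|P|\geqslant N\log N-N-1\geqslant N(\log N-2)$.
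\end{proof}

\subsection{The motion of one card}

We call $\{bk,\dots,bk+k-1\}$ \emph{block} $b$, so that every row shuffle maps row $b$ onto block $b$. Define an operator $A$ on real functions on $[N]$ by
\[
(Ah)(bk+a)=\frac1k\sum_{a'\in[k]}h(a'n+b).
\]
Since $P$ is transitive, $A$ carries the law of the position of a card through one random row shuffle. Its matrix is doubly stochastic. If $y$ lies in row $b$ then $ky\equiv bk\pmod N$, and induction gives
\begin{equation}\label{eq:Aj}
A^j\one_y=k^{-j}\sum_{c\in[k^j]}\one_{k^jy+c},
\end{equation}
where subscripts are read modulo $N$. Let $u$ be the constant function $1/N$.

\begin{lem}\label{lem:spread}
For all $j\geqslant0$ and $y\in[N]$ we have $\|A^j\one_y-u\|^2\leqslant k^{-j}$. Hence, if the values of $h$ sum to zero, then $\|A^jh\|^2\leqslant k^{-j}\|h\|_1^2$.
\end{lem}

\begin{proof}
Let $r$ be the remainder of $k^j$ modulo $N$. By \eqref{eq:Aj}, $A^j\one_y-u=k^{-j}(\one_I-r/N)$ for a set $I$ of size $r$. The square of its norm is $k^{-2j}r(1-r/N)\leqslant k^{-j}$. For the second assertion, write $A^jh=\sum_yh(y)(A^j\one_y-u)$.
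\end{proof}

The positions from which a card can reach $y$ in $j$ shuffles form the set
\[
Q_j(y)=\{z\in[N]\mid y\equiv k^jz+c\!\!\pmod N\text{ for some }c\in[k^j]\}.
\]
Here $Q_1(y)$ is row $\lfloor y/k\rfloor$, and $Q_{j+1}(y)$ is the union of the rows $Q_1(z)$ over $z\in Q_j(y)$.

\begin{lem}\label{lem:cones}
Suppose that $k^j\leqslant n$. The following hold:
\begin{enumerate}
\item $|Q_j(y)|=k^j$, and $(A^jh)(y)$ is the mean of $h$ on $Q_j(y)$;
\item if $y$ and $y'$ are distinct positions in one row, then $Q_j(y)\cap Q_j(y')=\varnothing$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:Aj}, the $(y,z)$-entry of $A^j$ is $k^{-j}$ if $z\in Q_j(y)$, and is $0$ otherwise. As $A^j$ is doubly stochastic, (1) follows. A common element of $Q_j(y)$ and $Q_j(y')$ would give $y-y'\equiv c-c'\pmod N$ with $|c-c'|<n$. Since $n$ divides both $y-y'$ and $N$, this forces $c=c'$, and so $y=y'$.
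\end{proof}

\subsection{Quoted results}

The first is Hoeffding's inequality for sampling without replacement.

\begin{lem}[\cite{Hoeffding}]\label{lem:hoeffding}
Let $F$ be a uniformly random subset of $[N]$ of a given size $\varphi>N/5$, let $Q\subseteq[N]$, and let $0<\delta<1/5$. Then
\[
\Prob(|F\cap Q|<\delta|Q|)\leqslant\exp(-\theta|Q|),\qquad\text{where }\theta=2(1/5-\delta)^2.
\]
\end{lem}

\begin{lem}[{\cite[Theorem 1.1]{LS}}]\label{lem:zeta}
For fixed $s>0$ we have $\sum_{\chi\in\Irr(\sym(m))}\chi(1)^{-s}=2+O(m^{-s})$.
\end{lem}

The last is the theorem of Caputo, Liggett and Richthammer, which is used only in Section~\ref{sec:interchange}.

\begin{lem}[{\cite[Theorem 1.1]{CLR}}]\label{lem:clr}
Let $c_{ab}$ and $\lambda$ be as in Theorem~\ref{thm:interchange}, and let $\psi$ be a unitary representation of $\sym(N)$. On the orthogonal complement of the invariant vectors, every eigenvalue of $\sum_{a<b}c_{ab}\big(1-\psi((a\,b))\big)$ is at least $\lambda$.
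\end{lem}

\section{From one card to the deck}\label{sec:reduction}

In this section we prove Theorem~\ref{thm:reduction}. Let $G=\sym(N)$, and let $g$ have law $\mu$. For $S\subseteq[N]$, let $\varepsilon(S)$ be the total variation distance between the law of $(z^g)_{z\notin S}$ and the uniform distribution on injections from $[N]\setminus S$ to $[N]$.

\begin{lem}\label{lem:most}
There is a partition of $[N]$ into sets $S_1,\dots,S_5$ such that
\[
\sum_{i=1}^5\varepsilon(S_i)\leqslant5N\sqrt{\Delta(\mu)/2}.
\]
\end{lem}

\begin{proof}
Let $m\geqslant\lfloor N/5\rfloor$, and list the cards in a uniformly random order $x_1,\dots,x_N$, independent of $g$. Put $T_i=\{x_i,\dots,x_N\}$. Given the order, let $q_i$ be the conditional law of $x_i^g$ given $x_1^g,\dots,x_{i-1}^g$. Let $D$ be the relative entropy of $(x_1^g,\dots,x_{N-m}^g)$ with respect to the uniform distribution on injections. By the chain rule, and since relative entropy is at most $\chi^2$-divergence,
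\[
\E D\leqslant\sum_{i=1}^{N-m}|T_i|\ \E\sum_{y\in T_i^g}\Big(q_i(y)-\frac1{|T_i|}\Big)^2.
\]
Now $T_i$ is a uniformly random set of size $N-i+1\geqslant m+1>N/5$, and $x_i$ is uniform in $T_i$. Hence $\E D\leqslant N^2\Delta(\mu)$. By the inequalities of Pinsker and Jensen, a uniformly random $m$-set $S$ satisfies $\E\,\varepsilon(S)\leqslant N\sqrt{\Delta(\mu)/2}$. The lemma follows by averaging over all partitions into five sets with prescribed sizes in $\{\lfloor N/5\rfloor,\lceil N/5\rceil\}$.
\end{proof}

Fix such a partition, and let $H_i=\sym(S_i)\leqslant G$. The coset $H_ih$ consists of the permutations that agree with $h$ outside $S_i$. For a function $\nu$ on $G$ and an irreducible unitary representation $\psi$ of degree $d_\psi$, write $\widehat\nu(\psi)=\sum_h\nu(h)\psi(h)$. Plancherel's formula reads
\begin{equation}\label{eq:plancherel}
\sum_\psi d_\psi\|\widehat\nu(\psi)\|^2=|G|\,\|\nu\|^2.
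\end{equation}

\begin{lem}\label{lem:fourier}
Suppose that $\nu\geqslant0$, and that $\nu(H_ih)\leqslant|H_i|/|G|$ for all $i$ and all $h\in G$. Then $\|\widehat\nu(\psi)\|^2\leqslant C_1d_\psi^{-11/20}$ for every irreducible $\psi$, where $C_1$ is an absolute constant.
\end{lem}

\begin{proof}
For $\chi\in\Irr(H_i)$, let $\pi_\chi$ be the function that equals $\chi(1)\chi/|H_i|$ on $H_i$ and vanishes elsewhere. Then $\|\pi_\chi\|^2=\chi(1)^2/|H_i|$, and $\widehat{\pi_\chi}(\psi)$ is the orthogonal projection onto the $\chi$-isotypic component of $\psi|_{H_i}$.

\medskip\noindent
\emph{Claim 1. $\|\widehat{\pi_\chi}(\psi)\widehat\nu(\psi)\|^2\leqslant\chi(1)^2/d_\psi$.}\quad
We have $\pi_\chi*\nu=\sum_h\nu(h)\,\pi_\chi*\one_h$, where $\pi_\chi*\one_h$ is supported on $H_ih$ and has norm $\|\pi_\chi\|$. So the restriction of $\pi_\chi*\nu$ to any one coset has norm at most $\|\pi_\chi\||H_i|/|G|$. Summing squares over the $|G|/|H_i|$ cosets gives $\|\pi_\chi*\nu\|^2\leqslant\chi(1)^2/|G|$, and the claim follows from \eqref{eq:plancherel}.

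\medskip\noindent
\emph{Claim 2. Put $D=d_\psi^{1/5}$. Then $\sum_i\sum_\chi\widehat{\pi_\chi}(\psi)\geqslant I$, where the inner sum is over $\chi\in\Irr(H_i)$ with $\chi(1)\leqslant D$.}\quad
Decompose $\psi$ into isotypic components for $H_1\times\dots\times H_5$. If the type $\chi_1\otimes\dots\otimes\chi_5$ occurs, then $\prod_i\chi_i(1)\leqslant d_\psi$, and so $\chi_i(1)\leqslant D$ for some $i$. Thus the sum acts on each component as a positive integer.

\medskip
Combining the claims, and then using Lemma~\ref{lem:zeta} with $s=1/4$, we obtain
\[
\|\widehat\nu(\psi)\|^2\leqslant\frac1{d_\psi}\sum_{i=1}^5\sum_{\chi(1)\leqslant D}\chi(1)^2\leqslant\frac{D^{9/4}}{d_\psi}\sum_{i=1}^5\sum_{\chi\in\Irr(H_i)}\chi(1)^{-1/4}\leqslant C_1d_\psi^{-11/20}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Let $\varepsilon=\sum_i\varepsilon(S_i)$. For each $i$, obtain $\nu_i$ from $\mu$ by scaling down every coset of $H_i$ that has mass greater than $|H_i|/|G|$, until it has exactly that mass. Then $\|\mu-\nu_i\|_1=\varepsilon(S_i)$. The pointwise minimum $\nu$ of $\nu_1,\dots,\nu_5$ satisfies the hypothesis of Lemma~\ref{lem:fourier}, and $\|\mu-\nu\|_1\leqslant\varepsilon$.

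Let $\alpha$ be the total mass of $\nu$, let $s'=\sum_h\nu(h)\sgn(h)$, and put $V'=(\alpha^2+s'^2\sgn)/|G|$. The transforms of $\nu*\nu$ and $V'$ agree on the two linear characters, and the transform of $V'$ vanishes elsewhere. By the Cauchy--Schwarz inequality, \eqref{eq:plancherel}, and Lemmas~\ref{lem:fourier} and~\ref{lem:zeta},
\[
\|\nu*\nu-V'\|_1^2\leqslant\sum_{d_\psi>1}d_\psi\|\widehat\nu(\psi)\|^4\leqslant C_1^2\sum_{d_\psi>1}d_\psi^{-1/10}=O(N^{-1/10}).
\]
Also $\|\mu*\mu-\nu*\nu\|_1\leqslant2\varepsilon$, and $\|V_\mu-V'\|_1\leqslant|1-\alpha^2|+|s^2-s'^2|\leqslant4\varepsilon$. Hence $\|\mu*\mu-V_\mu\|_{\TV}\leqslant3\varepsilon+O(N^{-1/20})$. Finally $3\varepsilon\leqslant11N\sqrt{\Delta(\mu)}$ by Lemma~\ref{lem:most}.
\end{proof}

\section{A hidden card under row shuffles}\label{sec:onecard}

Throughout this section $P$ is transitive, $N/5<\varphi\leqslant N$ and $0<\delta<1/5$. We put $\beta=\beta(P,\delta)$ and take $\theta$ from Lemma~\ref{lem:hoeffding}. Let $g_t$ be the product of the first $t$ random row shuffles, and choose $S$ and $x$ as in the definition of $\Delta_\varphi$, independently of the shuffles. We call the cards in $S$ \emph{hidden}. They occupy the set $F_t=S^{g_t}$, which for each $t$ is a uniformly random $\varphi$-subset of $[N]$.

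We now let the observer watch the cards outside $S$ at all times up to $t$. Let $p_t$ be the resulting conditional law of $x^{g_t}$, and put
\[
f_t=p_t-\varphi^{-1}\one_{F_t}\qquad\text{and}\qquad e_t=\E\|f_t\|^2.
\]
Thus $f_t$ vanishes outside $F_t$ and its values sum to zero. This observer knows more than the one in the introduction, so Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\Delta_\varphi(\mu_t)\leqslant e_t.
\end{equation}
Let $\mathcal G_t$ be the $\sigma$-field generated by $S$, $x$ and all the choices made in the first $t$ shuffles.

\begin{lem}\label{lem:step}
Let $b\in[n]$, let $\Phi=\{a\in[k]\mid an+b\in F_t\}$, and let $\tau\in P$ be the order used for row $b$ in shuffle $t+1$. Then, for each $a\in[k]$, the position $bk+a^\tau$ lies in $F_{t+1}$ if and only if $a\in\Phi$, and
\begin{equation}\label{eq:step}
f_{t+1}(bk+a^\tau)=\frac1{|a^{K_\Phi}|}\sum_{a'\in a^{K_\Phi}}f_t(a'n+b).
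\end{equation}
\end{lem}

\begin{proof}
The first assertion is clear. In this shuffle the observer learns the restriction of $\tau$ to $[k]\setminus\Phi$, that is, the coset $K_\Phi\tau$, and likewise for the other rows. The new shuffle is independent of the past, and $F_t$ was already known. So, given the new information, $x^{g_t}$ still has law $p_t$ and is independent of the row orders, which are uniform on their cosets. This gives \eqref{eq:step} with $p$ in place of $f$. The same formula holds for the indicator functions of $F_t$ and $F_{t+1}$, since $\Phi$ is a union of $K_\Phi$-orbits.
\end{proof}

Averaging does not increase norms, so
\begin{equation}\label{eq:monotone}
\|f_{t+1}\|\leqslant\|f_t\|\leqslant\|f_0\|\leqslant1.
\end{equation}
Averaging also preserves the sum over each row, so the transitivity of $P$ gives
\begin{equation}\label{eq:mean}
\E(f_{t+1}\mid\mathcal G_t)=Af_t\qquad\text{and}\qquad\E(\one_{F_{t+1}}\mid\mathcal G_t)=A\one_{F_t}.
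\end{equation}

The operator $A$ does not contract every function of sum zero. We show next that its powers do contract $f_t$ on average, since $f_t$ is built up from independent local fluctuations.

\begin{lem}\label{lem:noise}
For all $j,s\geqslant0$,
\[
\E\|A^jf_s\|^2\leqslant4k^{-j-s}+\kappa\sum_{i=1}^sk^{-j-s+i}e_i,
\]
where $\kappa=k$ in general, and $\kappa=2$ if $P=\sym(k)$.
\end{lem}

\begin{proof}
Let $\xi_i=f_i-Af_{i-1}$, and let $\xi_{i,b}$ be the part of $\xi_i$ supported on block $b$. The values of $\xi_{i,b}$ sum to zero, while $Af_{i-1}$ is constant on blocks. Hence $\sum_b\|\xi_{i,b}\|^2\leqslant\|f_i\|^2$. Given $\mathcal G_{i-1}$, the functions $\xi_{i,b}$ for $b\in[n]$ are independent and have mean zero, by Lemma~\ref{lem:step} and \eqref{eq:mean}. Since $f_s=A^sf_0+\sum_{i=1}^sA^{s-i}\xi_i$, it follows that
\[
\E\|A^jf_s\|^2=\E\|A^{j+s}f_0\|^2+\sum_{i=1}^s\sum_{b\in[n]}\E\|A^{j+s-i}\xi_{i,b}\|^2.
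\]
As $\|f_0\|_1\leqslant2$, the first term is at most $4k^{-j-s}$ by Lemma~\ref{lem:spread}. It remains to show that $\xi=\xi_{i,b}$ satisfies $\E\|A^\ell\xi\|^2\leqslant\kappa k^{-\ell}\,\E\|\xi\|^2$ for all $\ell$. For $\kappa=k$ this follows from Lemma~\ref{lem:spread}, since $\|\xi\|_1^2\leqslant k\|\xi\|^2$.

Suppose that $P=\sym(k)$. Given $\mathcal G_{i-1}$, the function $\xi$ is a fixed vector $v$ of sum zero whose $k$ coordinates have been permuted uniformly at random. Its covariance matrix is therefore $\|v\|^2(I-J/k)/(k-1)$, where $J$ is the all-ones matrix, and this is at most $\|v\|^2I/(k-1)$. Writing $A^\ell\xi=\sum_y\xi(y)(A^\ell\one_y-u)$, with $y$ running over block $b$, we obtain
\[
\E(\|A^\ell\xi\|^2\mid\mathcal G_{i-1})\leqslant\frac{\|v\|^2}{k-1}\sum_y\|A^\ell\one_y-u\|^2\leqslant2k^{-\ell}\|v\|^2.\qedhere
\]
\end{proof}

The next lemma is the main step. The difficulty is that $f_t$ might be large precisely in those rows which hold too few hidden cards for any averaging to occur. Lemma~\ref{lem:cones} rules this out, because the positions in a row have disjoint recent histories.

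\begin{lem}\label{lem:loss}
If $1\leqslant j\leqslant t$ and $k^j\leqslant n$, then
\[
e_{t+1}\leqslant\beta e_t+\delta^{-1}\E\|A^jf_{t-j}\|^2+N\exp(-\theta k^j).
\]
\end{lem}

\begin{proof}
Let $\mathcal E$ be the event that $|F_{t-j}\cap Q_j(y)|\geqslant\delta k^j$ for all $y\in[N]$. It belongs to $\mathcal G_{t-j}$, and by Lemma~\ref{lem:hoeffding} it fails with probability at most $N\exp(-\theta k^j)$. In view of \eqref{eq:monotone}, its failure contributes at most this amount to $e_{t+1}$.

Now condition on $\mathcal G_{t-j}$, assume that $\mathcal E$ holds, and write $\E'$ and $\Prob'$ for conditional expectation and probability. Fix a row $b$, let $\Phi$ be as in Lemma~\ref{lem:step}, and put
\[
X_a=f_t(an+b)\qquad\text{and}\qquad h_a=(A^jf_{t-j})(an+b)\qquad(a\in[k]).
\]

\medskip\noindent
\emph{Claim 1. The $k$ pairs $(X_a,\one_\Phi(a))$ are independent. Also $\E'X_a=h_a$ and $\Prob'(a\in\Phi)\geqslant\delta$.}\quad
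Apply Lemma~\ref{lem:step} $j$ times. It shows that the pair $(f_t(y),\one_{F_t}(y))$ is determined by $\mathcal G_{t-j}$ together with, for each $i=1,\dots,j$, the orders used in shuffle $t-i+1$ for the rows contained in $Q_i(y)$. By Lemma~\ref{lem:cones}(2), distinct positions $y$ in row $b$ involve disjoint sets of these independent choices. The remaining assertions follow from \eqref{eq:mean}, Lemma~\ref{lem:cones}(1) and the definition of $\mathcal E$.

\medskip
Let $w_{aa'}(\Phi)$ be $1/|a^{K_\Phi}|$ if $a'\in a^{K_\Phi}$, and $0$ otherwise. The matrix $w(\Phi)$ is symmetric and its rows sum to $1$. By \eqref{eq:step}, block $b$ contributes $\sum_{a,a'}w_{aa'}(\Phi)X_aX_{a'}$ to $\|f_{t+1}\|^2$.

\medskip\noindent
\emph{Claim 2. $\E'\big(w_{aa}(\Phi)X_a^2\big)\leqslant\beta\,\E'X_a^2$.}\quad
Since $X_a=0$ unless $a\in\Phi$, we may replace $\Phi$ by $\Phi\cup\{a\}$, which is independent of $X_a$ by Claim~1. The left side is thus $\E'w_{aa}(\Phi\cup\{a\})\cdot\E'X_a^2$. Enlarging $\Phi$ enlarges $K_\Phi$, and so cannot increase $w_{aa}$. Hence the first factor is at most its value when each other pile is included independently with probability exactly $\delta$. As $P$ is transitive, that value is $\beta$.

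\medskip\noindent
\emph{Claim 3. $\sum_{a\neq a'}\E'\big(w_{aa'}(\Phi)X_aX_{a'}\big)\leqslant\delta^{-1}\sum_ah_a^2$.}\quad
In the same way, the term indexed by $a\neq a'$ equals $W_{aa'}h_ah_{a'}$, where $W_{aa'}=\E'w_{aa'}(\Phi\cup\{a,a'\})$. These numbers are symmetric and non-negative. By Claim~1, $\delta W_{aa'}\leqslant\E'w_{aa'}(\Phi\cup\{a\})$, and therefore $\sum_{a'\neq a}W_{aa'}\leqslant\delta^{-1}$. The claim follows from $h_ah_{a'}\leqslant(h_a^2+h_{a'}^2)/2$.

\medskip
Summing over the rows, we find that on $\mathcal E$,
\[
\E'\|f_{t+1}\|^2\leqslant\beta\,\E'\|f_t\|^2+\delta^{-1}\|A^jf_{t-j}\|^2.
\]
Taking expectations completes the proof.
\end{proof}

For $P=\sym(k)$ with $k$ large there is a simpler estimate, which does not need $k\leqslant n$.

\begin{lem}\label{lem:largek}
If $P=\sym(k)$, then $e_{t+1}\leqslant\delta^{-1}\E\|Af_t\|^2+N\exp(-\theta k)$ for all $t\geqslant0$.
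\end{lem}

\begin{proof}
By Lemma~\ref{lem:hoeffding}, outside an event of probability at most $N\exp(-\theta k)$ every row contains at least $\delta k$ points of $F_t$. Suppose that this is so, and let $r$ be the sum of $f_t$ over row $b$. The set $\Phi$ for this row is a single $K_\Phi$-orbit. Hence block $b$ contributes $r^2/|\Phi|\leqslant r^2/(\delta k)$ to $\|f_{t+1}\|^2$, and it contributes $r^2/k$ to $\|Af_t\|^2$.
\end{proof}

\begin{prop}\label{prop:decay}
Suppose that $1/k<\gamma<1$, that $j\geqslant1$ with $k^j\leqslant n$, and that
\begin{equation}\label{eq:condition}
\beta+\frac{4k}{\delta}\cdot\frac{(k\gamma)^{-j}}{1-(k\gamma)^{-1}}+N^4\exp(-\theta k^j)\leqslant\gamma.
\end{equation}
Then $\Delta(\mu_t)\leqslant\max\{\gamma^{t-j},N^{-3}\}$ for all $t$.
\end{prop}

\begin{proof}
Put $m_t=\gamma^{t-j}$. By \eqref{eq:monotone}, $e_t\leqslant m_t$ for $t\leqslant j$. Suppose that $t\geqslant j$, that $m_t\geqslant N^{-3}$, and that $e_i\leqslant m_i$ for all $i\leqslant t$. Lemma~\ref{lem:noise} with $s=t-j$ gives
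\[
\E\|A^jf_s\|^2\leqslant4k^{1-j}\sum_{i=0}^sk^{i-s}m_i=4k(k\gamma)^{-j}m_t\sum_{i=0}^s(k\gamma)^{i-s}.
\]
Also $N\exp(-\theta k^j)\leqslant N^4\exp(-\theta k^j)m_t$. So Lemma~\ref{lem:loss} and \eqref{eq:condition} yield $e_{t+1}\leqslant\gamma m_t=m_{t+1}$. Thus $e_t\leqslant m_t$ up to and including the first $t$ with $m_t<N^{-3}$, and afterwards $e_t\leqslant N^{-3}$ by \eqref{eq:monotone}. This holds for every $\varphi>N/5$, so the result follows from \eqref{eq:jensen}.
\end{proof}

\section{Mixing times of row shuffles}\label{sec:proofs}

The lower bounds in Theorems~\ref{thm:main} and~\ref{thm:sym} and Corollary~\ref{cor:thorp} follow from Lemma~\ref{lem:lower}, using $k!\leqslant k^k$ for Theorem~\ref{thm:sym}. For the upper bounds, note that $\sgn(\sigma_{\bm\tau})=\sgn(\sigma)\prod_b\sgn(\tau_b)$. So for $t\geqslant1$ the mean of $\sgn(g_t)$ is $0$ if $P$ contains an odd permutation, and is $\pm1$ otherwise. In both cases $V_{\mu_t}=U_{2t}$, and Theorem~\ref{thm:reduction} gives
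\begin{equation}\label{eq:d2t}
d(2t)\leqslant11N\sqrt{\Delta(\mu_t)}+C_0N^{-1/20}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\gamma$ with $\beta(P)<\gamma<1$, and fix $0<\epsilon<1$. Then $k\gamma>1$. Since $\beta(P,\delta)$ is a polynomial in $\delta$, we can choose $\delta<1/5$ with $\beta(P,\delta)<\gamma$. Let $j$ be least such that $k^j\geqslant\log^2N$. As $n\to\infty$ we have $j\to\infty$ and $j=O(\log\log N)$, and the last two terms on the left of \eqref{eq:condition} tend to zero. So Proposition~\ref{prop:decay} applies for large $n$. It gives $\Delta(\mu_t)\leqslant N^{-2-\epsilon}$ for
\[
t=j+\left\lceil\frac{(2+\epsilon)\log N}{\log(1/\gamma)}\right\rceil,
\]
and then $d(2t)\to0$ by \eqref{eq:d2t}. As $\epsilon$ and $\gamma-\beta(P)$ may be arbitrarily small, the theorem follows, and with it Corollary~\ref{cor:thorp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
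Take $\delta=1/10$. By \eqref{eq:d2t}, it suffices to find $t=O(\log N/\log k)$ with $\Delta(\mu_t)\leqslant N^{-3}$. All the estimates below are uniform in $k$ as $N\to\infty$.

\medskip\noindent
\emph{Case 1. $k<\log^2N$.}\quad
Here $0^{K_\Phi}=\Phi$, so $\beta$ is the mean of $1/(1+B)$ for a binomial variable $B$ with parameters $k-1$ and $\delta$. Therefore
\[
\beta=\frac{1-(1-\delta)^k}{k\delta}\leqslant\min\Big\{\frac{19}{20},\frac{10}k\Big\}\leqslant k^{-1/50},
\]
where we use the first entry of the minimum for $k\leqslant11$ and the second for $k\geqslant12$. Put $\gamma=k^{-1/100}$, so that $\gamma-\beta\geqslant(1-2^{-1/100})\gamma$. Let $j$ be least such that $k^j\geqslant\log^2N$. Then $j\geqslant2$, and $k^j<\log^4N\leqslant n$ for large $N$. After division by $\gamma$, the second term in \eqref{eq:condition} is at most a constant multiple of
\[
k^{1.01-0.99j}\leqslant k^{-0.48j}\leqslant(\log N)^{-0.96},
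\]
and the third is at most $N^5\exp(-\theta\log^2N)$. So \eqref{eq:condition} holds for large $N$. By Proposition~\ref{prop:decay} we may take $t=j+\lceil300\log N/\log k\rceil$, and $j\leqslant\log N/\log k$.

\medskip\noindent
\emph{Case 2. $k\geqslant\log^2N$.}\quad
Suppose that $k^{-t/2}\geqslant N^{-3}$, and that $e_i\leqslant k^{-i/2}$ for all $i\leqslant t$. By Lemma~\ref{lem:largek}, and Lemma~\ref{lem:noise} with $\kappa=2$,
\[
e_{t+1}\leqslant\frac{40}k\sum_{i=0}^tk^{i-t}k^{-i/2}+N\exp(-\theta k)\leqslant k^{-t/2}\left(\frac{40}{k(1-k^{-1/2})}+N^4\exp(-\theta k)\right).
\]
For large $N$ the bracket is at most $k^{-1/2}$, since $\log^2N\leqslant k\leqslant N$. By induction, $e_t\leqslant N^{-3}$ for $t=\lceil6\log N/\log k\rceil$, and \eqref{eq:jensen} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reach}]
Let $r=\tmix(P,n)$ and let $X$ be the support of $\mu_r$. Then $X$ contains at least three quarters of the support of $U_r$. If $g$ lies in the support of $U_{2r}$, then the same is true of $X^{-1}g$. So these two sets meet, and $g$ is a product of $2r$ row shuffles. For $t>2r$ and $g$ in the support of $U_t$, apply this to $g\sigma^{2r-t}$.
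\end{proof}

\section{The interchange process}\label{sec:interchange}

In this section we prove Theorem~\ref{thm:interchange}. Let $\mu_t$ now denote the law of the interchange process at time $t$, started from the identity. We realise the process by giving each pair $\{a,b\}$ a Poisson clock of rate $2c_{ab}$. When the clock rings, a fair coin decides whether the two cards are exchanged.

Assume that $N\geqslant25$ and $N/5<\varphi\leqslant N$. Choose $S$ and $x$ as before, and let $F_t$ be the set of positions occupied by $S$ at time $t$. Let the observer see $S$, $x$, the clocks, and every coin except those tossed when both positions lie in $F_t$. This determines the paths of all cards outside $S$. Let $X_t$ and $X_t'$ be the positions of $x$ in two copies of the process which share everything that the observer sees, but toss the unseen coins independently. Given the observations, $X_t$ and $X'_t$ are independent with a common law $p_t$. As in \eqref{eq:jensen},
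\begin{equation}\label{eq:two}
\Delta_\varphi(\mu_t)\leqslant\E\|p_t-\varphi^{-1}\one_{F_t}\|^2=\Prob(X_t=X_t')-\varphi^{-1}.
\end{equation}

The triple $(F_t,X_t,X_t')$ is a Markov chain on
\[
\Omega=\{(F,y,z)\mid F\subseteq[N],\ |F|=\varphi,\ y,z\in F\}.
\]
The group $\sym(N)$ has two orbits on $\Omega$, namely $\Omega_0$, where $y=z$, and $\Omega_1$, where $y\neq z$. The chain starts from the uniform distribution on $\Omega_0$.

When the clock of $\{a,b\}$ rings, the state moves to a uniformly random element of its \emph{$\{a,b\}$-class}, defined as follows. If $a,b\in F$, the class is obtained by letting each of $y$ and $z$ that lies in $\{a,b\}$ range independently over $\{a,b\}$. Otherwise the class is the orbit of the state under the transposition $(a\,b)$. These classes partition $\Omega$, so averaging over them is an orthogonal projection $\Pi_{ab}$ on $\ell^2(\Omega)$. The generator of the chain is $-L$, where
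\[
L=\sum_{a<b}2c_{ab}(1-\Pi_{ab}).
\]

\begin{lem}\label{lem:gap}
Every eigenvalue of $L$ on the functions of sum zero is at least $\lambda/85$.
\end{lem}

\begin{proof}
Let $h$ be a real function on $\Omega$, and put $R=\langle h,Lh\rangle/\lambda$. It suffices to show that $h$ is within $\ell^2$-distance $\sqrt{85R}$ of a constant. Subtracting a constant, we may assume that $h$ has mean $0$ on $\Omega_1$. Let $m$ be its mean on $\Omega_0$.

\medskip\noindent
\emph{Claim 1. $\sum_{\Omega_0}(h-m)^2+\sum_{\Omega_1}h^2\leqslant R$.}\quad
Let $T_{ab}$ be the operator on $\ell^2(\Omega)$ induced by $(a\,b)$. Every $\{a,b\}$-class is invariant under $(a\,b)$, so $\Pi_{ab}\leqslant(1+T_{ab})/2$. Thus $L\geqslant\sum_{a<b}c_{ab}(1-T_{ab})$, and the claim follows from Lemma~\ref{lem:clr}.

\medskip
Put $c_y=\sum_{z\neq y}c_{yz}$. Testing the definition of $\lambda$ on $\one_y-u$ shows that $c_y\geqslant\lambda/2$. Define a weight $W$ on $\Omega_0$ by
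\[
W(F,y,y)=\sum_{z\in F\setminus\{y\}}c_{yz}/c_y.
\]
Then $0\leqslant W\leqslant1$, and the mean of $W$ on $\Omega_0$ is $(\varphi-1)/(N-1)\geqslant1/6$.

\medskip\noindent
\emph{Claim 2. $\sum_{\Omega_0}Wh^2\leqslant6R$.}\quad
For distinct $y,z\in F$, the four states $(F,y,y)$, $(F,y,z)$, $(F,z,z)$ and $(F,z,y)$ form a $\{y,z\}$-class. Let $v$ be the sum of the squared deviations of $h$ from its mean on this class. The class contributes $2c_{yz}v$ to $\langle h,Lh\rangle$, and
\[
\big(h(F,y,y)-h(F,y,z)\big)^2+\big(h(F,z,z)-h(F,z,y)\big)^2\leqslant2v.
\]
It follows that
\[
\sum_{(F,y,z)\in\Omega_1}c_{yz}\big(h(F,y,y)-h(F,y,z)\big)^2\leqslant\lambda R.
\]
Now multiply the inequality
\[
h(F,y,y)^2\leqslant2\big(h(F,y,y)-h(F,y,z)\big)^2+2h(F,y,z)^2
\]
by $c_{yz}/c_y$, and sum over $\Omega_1$. The first terms on the right sum to at most $4R$, since $c_y\geqslant\lambda/2$. The second terms sum to at most $2R$, by Claim~1 and since $c_{yz}\leqslant c_y$.

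\medskip
The two claims give
\[
\frac{|\Omega_0|m^2}6\leqslant\sum_{\Omega_0}Wm^2\leqslant2\sum_{\Omega_0}Wh^2+2\sum_{\Omega_0}(h-m)^2\leqslant14R.
\]
Using Claim~1 once more, $\|h\|^2\leqslant R+|\Omega_0|m^2\leqslant85R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interchange}]
Since $|\Omega_0|=|\Omega|/\varphi$, the function $h=\one_{\Omega_0}-\varphi^{-1}$ has sum zero, and $\|h\|^2\leqslant|\Omega_0|$. By \eqref{eq:two} and Lemma~\ref{lem:gap},
\[
\Delta_\varphi(\mu_t)\leqslant\frac{\langle h,\exp(-tL)h\rangle}{|\Omega_0|}\leqslant\exp(-\lambda t/85).
\]
Take $t=255\lambda^{-1}\log N$, so that $\Delta(\mu_t)\leqslant N^{-3}$. By Lemma~\ref{lem:clr} applied to the sign character, the mean of the sign under $\mu_t$ is at most $\exp(-\lambda t)$ in absolute value. So $V_{\mu_t}$ is within $1/N$ of uniform. Theorem~\ref{thm:reduction} now shows that $\mu_{2t}$ is within $O(N^{-1/20})$ of uniform, with an absolute implied constant. Thus the mixing time is at most $510\lambda^{-1}\log N$ once $N$ exceeds an absolute constant. For the finitely many smaller values of $N$, Lemma~\ref{lem:clr} bounds the distance from uniform at any time $t$ by $\sqrt{N!}\exp(-\lambda t)$, and we enlarge $C$ accordingly.
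\end{proof}

\end{document}
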